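\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks[1]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Decay of multilinear oscillatory integrals with polynomial phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
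Christ, Li, Tao and Thiele asked whether the integrals
\[ \int e^{2\pi i\lambda P(x)}f_1(\pi_1x)\cdots f_n(\pi_nx)\eta(x)\,dx \]
decay like a power of $\lambda$ whenever the polynomial $P$ is not a sum of polynomials in the linear maps $\pi_j$. We show that the answer is negative, both for four functions of two variables and for functions of one variable. When the kernels of the $\pi_j$ are pairwise transverse, which covers any number of functions of one variable, we also determine what is true. The integrals always tend to zero, uniformly over phases of bounded degree, and they decay like a power exactly when $P$ is not a sum of arbitrary, possibly nonmeasurable, functions of the $\pi_j$.
\end{abstract}

\maketitle

\section*{Notations/Conventions}
\begin{itemize}
\item We fix $V=\RR^m$, linear surjections $\pi_j:V\to A_j=\RR^{\kappa_j}$ for $1\le j\le n$, and $\eta\in C_c^\infty(V)$ with $\eta\ge0$ and $\eta(0)>0$. The real polynomials on $V$ of degree at most $d$ form the space $\RR_d[x]$.
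\item With $e(\alpha)=e^{2\pi i\alpha}$, we put
\[ \Lambda(P;f_1,\dots,f_n)=\int_V e(P(x))\prod_{j=1}^nf_j(\pi_jx)\,\eta(x)\,dx,\qquad \Lambda(P)=\sup|\Lambda(P;f_1,\dots,f_n)|. \]
The supremum is over Borel functions that are \emph{$1$-bounded}, i.e.\ $|f_j|\le1$. We say that $P$ has \emph{power decay} if $\Lambda(\lambda P)=O(\lambda^{-\eps})$ as $\lambda\to\infty$, for some $\eps>0$.
\item A polynomial $P$ is \emph{degenerate} if $P=\sum_j\phi_j\circ\pi_j$ with polynomials $\phi_j$. It is \emph{formally degenerate} if this identity holds everywhere with arbitrary functions $\phi_j:A_j\to\RR$. We write $\norm{P}_{\rm nd}$ for the distance from $P$ to the degenerate polynomials in a fixed norm on $\RR_d[x]$.
\item The family $(\pi_j)$ is \emph{transverse} if $\ker\pi_i+\ker\pi_j=V$ for $i\ne j$. If all $\kappa_j=1$, this holds once proportional maps are merged.
\item $\Delta_hf(u)=f(u+h)\overline{f(u)}$ and $\Delta_{\bh}=\Delta_{h_1}\cdots\Delta_{h_k}$. The Gowers norm of a bounded function of bounded support is given by $\norm f_{U^k}^{2^k}=\iint\Delta_\bh f(u)\,du\,d\bh$.
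\item A function of vector variables $z_1,\dots,z_K$ is \emph{split} if it is a product of $1$-bounded Borel functions, each independent of at least one $z_l$.
\item Tensor products are taken over $\ZZ$, never over $\RR$. For real vector spaces this is the same as taking them over $\QQ$.
\item $X\lesssim Y$ means $X\le CY$, where $C$ may depend on the fixed data, on degrees, and on the sizes of supports.
\end{itemize}

\section{Introduction}
A degenerate phase can be absorbed into the functions $f_j$, so it produces no decay. M. Christ, X. Li, T. Tao and C. Thiele proved a converse in two cases.

\begin{theorem}[\cite{CLTT}]\label{known}
Every nondegenerate polynomial has power decay, provided that either
\begin{enumerate}
\item $\kappa_j=m-1$ for all $j$, or
\item $\kappa_j=1$ for all $j$, the $\pi_j$ are in general position, and $n<2m$.
\end{enumerate}
\end{theorem}

The basic question posed in \cite{CLTT} is whether nondegeneracy implies power decay for every family $(\pi_j)$. Our approach to decay comes from ergodic theory, where I. Assani and R. Moore obtained the following bound in terms of the Gowers--Host--Kra seminorms.

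\begin{theorem}[{\cite[Lemma 2.3]{AM}}]\label{AMest}
Let $(X,\mu,T)$ be ergodic, let $a\ne b$ be nonzero integers, and let $f_1,f_2$ be real and $1$-bounded. Then
\[ \int\limsup_{N\to\infty}\sup_{\deg p\le k}\Big|\frac1N\sum_{l=1}^Nf_1(T^{al}x)f_2(T^{bl}x)e(p(l))\Big|^2d\mu\le C_{a,b,k}\min_{j=1,2}\hk{f_j}_{k+2}^2. \]
\end{theorem}

Their idea is that van der Corput differencing removes a polynomial phase at a cost that does not depend on its coefficients. The functions can then be replaced by structured ones for all phases at once, and Leibman's theorem on nilmanifolds \cite{Leibman} handles what is left. We carry this scheme over to oscillatory integrals. Together with a lower bound, it gives the following result.

\begin{theorem}\label{Main}
Let $d\ge1$.
\begin{enumerate}
\item (Uniform decay) If $(\pi_j)$ is transverse, then
\[ \lim_{R\to\infty}\ \sup\{\Lambda(P):P\in\RR_d[x],\ \norm P_{\rm nd}\ge R\}=0. \]
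\item (Obstruction) For any family $(\pi_j)$, if $P$ is formally degenerate, then $\Lambda(\lambda P)\ge\lambda^{-o(1)}$ as $\lambda\to\infty$. This is uniform over such $P$ in a bounded subset of $\RR_d[x]$.
\item (Power decay) If $(\pi_j)$ is transverse and $P$ is not formally degenerate, then $P$ has power decay.
\end{enumerate}
\end{theorem}

A nondegenerate polynomial can be formally degenerate, so the question of \cite{CLTT} has a negative answer. For instance, let $t\in\RR\setminus\{0,1\}$ and consider
\begin{equation}\label{example}
\iint_{\RR^2\times\RR^2}e(\lambda u_1v_2)\,f_1(u)f_2(v)f_3(u+v)f_4(u+tv)\,\eta(u,v)\,du\,dv.
\end{equation}
The phase is nondegenerate for every $t$, and \emph{it has power decay if and only if $t$ is algebraic} (Corollary \ref{four}). Corollary \ref{cone} gives a counterexample with functions of one variable. On the other hand, the answer is positive for all transverse families with algebraic coefficients (Corollary \ref{algebraic}). For such coefficients, both the general position hypothesis and the bound $n<2m$ can therefore be dropped from Theorem \ref{known}(2).

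Further cases of power decay were obtained by Christ \cite{ChristRed} and by Christ and D. Oliveira e Silva \cite{CO}. The latter work treats three functions on $\RR^\kappa$ with $m=2\kappa$ and the maps in general position, so \eqref{example} has the fewest functions possible in that setting. Christ \cite{ChristSub} used Szemer\'edi's theorem to prove qualitative bounds for the associated sublevel sets when nondegeneracy is witnessed by a finite set of points, and showed that such a witness exists for rational families. By linear algebra, having a finite witness is the same as not being formally degenerate. Thus Christ's condition is necessary for power decay in general and sufficient for transverse families.

The closest discrete results that we know are due to F. Manners. He proved polynomial bounds in the true complexity problem of Gowers and Wolf \cite{Man21}, and showed that the exponents must depend on the coefficients of the linear forms \cite{Man18}. Parts (3) and (2) are similar in spirit to these two results, although neither is used here.

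\subsection{Remarks} We do not prove (1) or (3) without transversality, and we do not compute the exponent in (3).

Several ingredients have earlier sources. The sets used in (2) build on the sets with small $B+tB$ of Konyagin and \L aba \cite{KL}. Field derivations are a known source of irregular solutions of linear functional equations \cite{KiLa}. The normalization in the proof of (1) is a variant of the Green--Tao factorization \cite{GT}, and is related to Altman's strong irrationality \cite{Altman}. The proof of (3) uses Gowers's additive quadruple and random selection arguments \cite{Gowers}. The latter is applied in an abstract form, as in the work of Mili\'cevi\'c \cite{Mil}. Passing to a dual function and lowering the order of its Gowers norm is a strategy taken from Peluse and Prendiville \cite{PP}; see also \cite{Man21}.

\section{Proof of Theorem \ref{Main}}
We begin with the analogue of Theorem \ref{AMest}, which bounds $\Lambda(P;f_1,\dots,f_n)$ by a Gowers norm uniformly in $P$. To prove (1), we use it to replace the $f_j$ by functions on nilmanifolds, and then apply an equidistribution theorem.

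For (2), we sample a formal identity $P=\sum\phi_j\circ\pi_j$ on a finite set that is almost as large as a grid of mesh $1/\lambda$ and whose projections are all well separated.

Part (3) follows the plan of (1), but it can afford only polynomial losses. We therefore replace nilmanifolds by approximately multiadditive frequency functions. Such functions respect the addition of $\RR$ but need not respect its multiplication, which explains why formal degeneracy appears.

\subsection{Proof of (1) of Theorem \ref{Main}}
We use van der Corput differencing in the following form. Let $Z=Z_1\times\dots\times Z_K$ be a product of cubes, let $F$ be bounded, and let $b$ be split. Applying the Cauchy--Schwarz inequality once in each variable gives
\begin{equation}\label{box}
\Big|\int_ZFb\Big|^{2^K}\lesssim\int_Z\int_Z\prod_{\omega\in\{0,1\}^K}\mathcal C^{|\omega|}F(z^\omega)\,dz^0dz^1,
\end{equation}
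where $z^\omega=(z_1^{\omega_1},\dots,z_K^{\omega_K})$ and $\mathcal C$ is complex conjugation. The right side is nonnegative.

\begin{lemma}\label{vdc}
Let $K\ge2$, let $f$ be a bounded function of bounded support on $A=\RR^\kappa$, and let $b$ be a split function on $A^K$ supported in a fixed bounded set. Then
\[ \Big|\int f(z_1+\dots+z_K)b(z)\,dz\Big|\lesssim\norm f_{U^K}. \]
\end{lemma}
\begin{proof}
Replace $z_1$ by $z_1+u$, with $u$ in the unit cube, and apply \eqref{box} with every $Z_l$ equal to one large cube $Z_0$. Integrate in $u$, and extend this integral to all of $A$ by positivity. The result is $\iint w(h_1)\cdots w(h_K)\Delta_\bh f(u)\,du\,d\bh$, where $w=1_{Z_0}*1_{-Z_0}$. Since $\widehat w\in L^1$, Fourier inversion writes this as an integral of Gowers inner products of modulations of $f$. Modulation preserves the $U^K$ norm, so the Gowers--Cauchy--Schwarz inequality finishes the proof.
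\end{proof}

\begin{lemma}\label{uniform}
Let $(\pi_j)$ be transverse and $K=\max(n,d+1)$. If $f_j$ is bounded with bounded support and the other $f_i$ are $1$-bounded, then
\[ \sup_{P\in\RR_d[x]}|\Lambda(P;f_1,\dots,f_n)|\lesssim\norm{f_j}_{U^K}. \]
\end{lemma}
\begin{proof}
Transversality gives $\pi_j(\ker\pi_i)=A_j$ for $i\neq j$. Choose linear right inverses $\sigma_1,\dots,\sigma_K$ of $\pi_j$ so that each such $\ker\pi_i$ contains the range of one of them. Replace $x$ by $x+\sum_l\sigma_lz_l$ and average over $z$ in the unit cube. Only a bounded set of $x$ contributes. We fix such an $x$, and by Fourier inversion we replace $\eta$ by a character, which we absorb into $P$.

Each monomial of $P(x+\sum\sigma_lz_l)$ omits some $z_l$, since $K>d$. Each $f_i$ with $i\ne j$ also omits some $z_l$. The integrand is thus $f_j(\pi_jx+\sum z_l)$ times a split function, and Lemma \ref{vdc} applies.
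\end{proof}

In a nilmanifold $G/\Gamma$, the group $G$ is always connected and simply connected. A map $g:\RR^\kappa\to G$ has \emph{degree at most $D$} if $\log g$ is a polynomial of degree at most $D$.

\begin{lemma}\label{inverse}
Given $\kappa$, $K\ge2$ and $R,\delta>0$, there are $D,\delta'>0$ and finitely many pairs $(G/\Gamma,F)$, with $F$ continuous and $1$-bounded on the nilmanifold $G/\Gamma$, with the following property. If $f$ is $1$-bounded and supported in $[-R,R]^\kappa$, and $\norm f_{U^K}\ge\delta$, then $|\int f(u)F(g(u)\Gamma)\,du|\ge\delta'$ for one of the pairs and some $g$ of degree at most $D$.
\end{lemma}
\begin{proof}
By approximation in $L^1$ we may assume $f(u)=a(\lfloor Nu\rfloor)$, where $N$ is large and $a:\ZZ^\kappa\to\CC$. Fixing the fractional parts of $Nu$ and $Nh_i$ and using the Gowers--Cauchy--Schwarz inequality, we find that $\sum_{l,\bh}\Delta_\bh a(l)\ge\delta^{2^K}N^{\kappa(K+1)}$. For a suitable integer $C$, the map $l\mapsto\sum_il_i(CN)^{i-1}$ is a Freiman isomorphism from the support of $a$ into an interval of length $O(N^\kappa)$.

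The inverse theorem of Green, Tao and Ziegler \cite[Theorem 1.3]{GTZ} says that a $1$-bounded sequence on an interval, with normalized $U^K$ norm bounded below, has correlation bounded below with a nilsequence. The nilmanifold $G_0/\Gamma_0$ comes from a finite list, and the function $F_0$ on it is $1$-bounded with bounded Lipschitz constant. By the Arzel\`a--Ascoli theorem, $F_0$ may be taken from a finite list too. Hence $|\sum_la(l)F_0(p(l)\Gamma_0)|\gtrsim_\delta N^\kappa$, where $p$ lies in the group $\mathcal G$ of polynomial maps $\RR^\kappa\to G_0$ adapted to the lower central series.

Let $\mathcal L=\{q\in\mathcal G:q(\ZZ^\kappa)\subset\Gamma_0\}$. Put $G=\mathcal G\rtimes\RR^\kappa$, where $v\in\RR^\kappa$ is written $\tau_v$ and $\tau_vq\tau_v^{-1}=q(\cdot+v)$, and put $\Gamma=\mathcal L\rtimes\ZZ^\kappa$. Then $G/\Gamma$ is a nilmanifold (cf.\ \cite[Appendix C]{GTZ}). Fix a nonzero continuous $\rho$ with $0\le\rho\le1$ and compact support in $(0,1)^\kappa$. The formula
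\[ F(\tau_vq\Gamma)=\sum_{l\in\ZZ^\kappa}\rho(v-l)F_0(q(l)\Gamma_0) \]
defines a continuous $1$-bounded function on $G/\Gamma$, and $g(u)=\tau_{Nu}p$ has the required property.
\end{proof}

We also need the quantitative form of Leibman's theorem. A \emph{horizontal character} of $H/\Gamma$ is a continuous homomorphism $\chi:H\to\RR$ with $\chi(\Gamma)\subset\ZZ$.

\begin{lemma}[Green--Tao]\label{equi}
Let $\Psi$ be continuous on a nilmanifold $H/\Gamma$, let $Z\subset V$ be a cube, and let $D,\eps>0$. There are a constant $C$ and finitely many nonzero horizontal characters with the following property. If $g:V\to H$ has degree at most $D$ and the mean of $\Psi(g(x)\Gamma)$ over $Z$ differs from $\int\Psi$ by more than $\eps$, then for one of these characters $\chi$, all nonconstant coefficients of $\chi\circ g$ are bounded by $C$.
\end{lemma}

This is \cite[Theorem 8.6]{GT} with equal side lengths (see the erratum), applied on a grid of mesh $1/N$ in $Z$ with $N\to\infty$. The reduction modulo $1$ in that theorem disappears, because the nonconstant coefficients of the sampled polynomial tend to zero.

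\begin{proof}[Proof of (1) of Theorem \ref{Main}]
Suppose that $P_\nu\in\RR_d[x]$ satisfy $P_\nu(0)=0$, $\norm{P_\nu}_{\rm nd}\to\infty$, and $|\Lambda(P_\nu;f_1,\dots,f_n)|\ge\delta$ for some $1$-bounded $f_j$ depending on $\nu$. Write this form as $\int f_1\tilde f$, where $\tilde f$ is the pushforward under $\pi_1$ of the remaining factors. The function $\tilde f$ is bounded and has bounded support, so $\int|\tilde f|^2\gtrsim\delta^2$. This last integral is the same form with $f_1$ replaced by the conjugate of $\tilde f$. Lemma \ref{uniform} therefore gives $\norm{\tilde f}_{U^K}\gtrsim\delta^2$, and Lemma \ref{inverse} lets us replace $f_1$ by a function $F(g(u)\Gamma)$. Repeating this for each index and passing to a subsequence, we obtain
\begin{equation}\label{nilcorr}
\Big|\int e(P_\nu(x))\prod_jF_j(g_{j,\nu}(\pi_jx)\Gamma_j)\,\eta(x)\,dx\Big|\ge\delta''>0,
\end{equation}
with fixed pairs $(G_j/\Gamma_j,F_j)$ and maps $g_{j,\nu}$ of bounded degree.

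Fix a nonprincipal ultrafilter on the indices $\nu$. We regard $(P_\nu)$ and $(\log g_{j,\nu})$ as polynomials $P$ and $\log g_j$ with coefficients in the ultrapower ${}^*\RR$. Let $\mathcal B\subset{}^*\RR$ be the ring of finite elements, and choose an \emph{$\RR$-linear} complement $\mathcal U$ of $\mathcal B$. We claim that
\[ g_j(u)\Gamma_j=\epsilon_j(u)g_j'(u)\Gamma_j, \]
where $\log\epsilon_j$ is a polynomial with coefficients in $\mathcal B$, and $\log g'_j$ is a polynomial with coefficients in $\mathcal U$ and no constant term.

To see this, first multiply $g_j$ on the right by a lattice element and on the left by a bounded element, so that $g_j(0)=1$. Let $Y$ be the $\mathcal B$-part of $\log g_j$, and suppose that it takes values in the $i$-th term of the lower central series. Modulo the next term we have $\log(\exp(-Y)g_j)\equiv\log g_j-Y$, so the $\mathcal B$-part of $\log(\exp(-Y)g_j)$ takes values in that next term. After finitely many such steps the claim follows. We also write $P=Q+P'$, where $Q$ and $P'$ have coefficients in $\mathcal B$ and $\mathcal U$ respectively.

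Consider the map
\[ g'(x)=\big(g_1'(\pi_1x),\dots,g'_n(\pi_nx),P'(x)\big) \]
into $G_1\times\dots\times G_n\times\RR$, with the lattice $\Gamma=\Gamma_1\times\dots\times\Gamma_n\times\ZZ$. Since $\mathcal U$ is a real vector space, $\log g'$ has coefficients in $\mathcal U$. Let $\mathfrak h$ be the smallest rational subalgebra whose ultrapower contains all values of $\log g'$, and let $H=\exp\mathfrak h$. For a nonzero horizontal character $\chi$ of $H/(H\cap\Gamma)$, the polynomial $\chi\circ g'$ is nonzero by minimality. Its coefficients lie in $\mathcal U$, so one of its nonconstant coefficients is infinite.

By Lemma \ref{equi}, the maps $g'_\nu$ equidistribute in $H/(H\cap\Gamma)$ on every cube, along the ultrafilter. Also $\epsilon_j$ and $Q$ have locally uniform limits $\epsilon_j^\circ$ and $Q^\circ$. Cutting the support of $\eta$ into small cubes, we see that the integral in \eqref{nilcorr} tends to
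\[ \int\eta(x)e(Q^\circ(x))\int_{H/(H\cap\Gamma)}e(z)\prod_jF_j(\epsilon_j^\circ(\pi_jx)y_j)\,d(y_1,\dots,y_n,z)\,dx. \]
If $(0,\dots,0,1)\in\mathfrak h$, the inner integral vanishes, contrary to \eqref{nilcorr}. So some linear functional vanishes on $\mathfrak h$ and equals $1$ at $(0,\dots,0,1)$. Applying it to $\log g'$ expresses $P'$ as a sum of polynomials in the $\pi_j$. Hence $\norm{P_\nu}_{\rm nd}$ is bounded along the ultrafilter, which is a contradiction.
\end{proof}

\subsection{Proof of (2) of Theorem \ref{Main}}
Fix $r\ge1$ and a finite set $\mathcal T\subset\RR$ containing $0$ and $1$. For $B\subset\RR$, let
\[ B^*=\{c_1b_1+\dots+c_rb_r:\ c_i\in\mathcal T,\ b_i\in B\}\supset B. \]

\begin{lemma}\label{sets}
Let $0<\eps<1$. For all sufficiently small $\delta>0$, there is a finite set $B\subset[-\eps,\eps]$ such that $|B|\ge\delta^{-1+\eps}$ and $B^*$ is $\delta$-separated.
\end{lemma}
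\begin{proof}
Let $M_K$ be the additive group generated by the products of $K$ elements of $\mathcal T$. It is free of rank $d_K$, with $1\le d_K\le(K+1)^{|\mathcal T|}$. This growth is polynomial, so $d_{K+1}\le(1+\eps/4)d_K$ for some $K$. Let $B_0$ be a box of side $R$ at the origin of $M_K$. Then $B_0^*-B_0^*$ lies in a box of side $O(R)$ in $M_{K+1}$. We fix $R$ so large that $|B_0|\ge2$ and
\[ L:=|B_0^*-B_0^*|\le|B_0|^{1+\eps/2}. \]
Let $\mu$ be the least positive element of $B_0^*-B_0^*$, and let $c=\eps/\max_{b\in B_0}|b|$. Take the largest integer $N$ with $2\delta NL^N<c\mu$, so that $L^N=\delta^{-1+o(1)}$.

Choose $\theta$ uniformly from $[0,c/N]^N$. For each nonzero $z\in(B_0^*-B_0^*)^N$, the probability that $|\theta\cdot z|<\delta$ is at most $2\delta N/(c\mu)$. So for some $\theta$ none of these events occurs. Put $B=\theta\cdot B_0^N$. Then $B^*\subset\theta\cdot(B_0^*)^N$ is $\delta$-separated, and $|B|=|B_0|^N\ge\delta^{-1+\eps}$ for small $\delta$.
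\end{proof}

\begin{proof}[Proof of (2) of Theorem \ref{Main}]
Let $P=\sum\phi_j\circ\pi_j$. Choose linear coordinates on $V$ such that $x_1,\dots,x_r$ are components of the maps $\pi_j$ and span all of their components. Then $P$ and the $\pi_j$ depend only on $x_1,\dots,x_r$. Let $\mathcal T$ consist of $0$, $1$ and the matrix entries of the $\pi_j$. Take $\eps$ so small that $\eta>0$ on $[-2\eps,2\eps]^m$, and let $B$ be given by Lemma \ref{sets} with $\delta=1/\lambda$. For a small constant $c>0$, put
\[ \Omega=\{x:\ x_i\in B+[0,c\delta]\text{ for all }i\le r\}. \]
By the choice of coordinates, $1_\Omega$ is a product of indicator functions of the $\pi_jx$.

Define a step function $g_j$ as follows. If $u$ is within $\delta/3$ of a point $u^*\in(B^*)^{\kappa_j}$, that point is unique, and we set $g_j(u)=\phi_j(u^*)$. Elsewhere we set $g_j=0$. For $x\in\Omega$, let $b\in B^r\times\{0\}$ satisfy $x_i\in b_i+[0,c\delta]$ for $i\le r$. Then $\pi_jb\in(B^*)^{\kappa_j}$ is within $\delta/3$ of $\pi_jx$. Hence
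\begin{equation}\label{sublevel}
\Big|P(x)-\sum_jg_j(\pi_jx)\Big|=|P(x)-P(b)|\le\frac1{10\lambda}\qquad(x\in\Omega).
\end{equation}
Here $c$ depends only on the fixed data and a bound for the coefficients of $P$. Taking $f_j=e(-\lambda g_j)$ times the indicator functions above, we obtain
\[ \Lambda(\lambda P)\ge\cos(\pi/5)\int_\Omega\eta\gtrsim_\eps(\delta|B|)^r\ge\lambda^{-r\eps}. \]
Since $\eps$ can be arbitrarily small, the proof is complete.
\end{proof}

\subsection{Proof of (3) of Theorem \ref{Main}}
Power decay fails exactly when $\Lambda(\lambda P)\ge\lambda^{-o(1)}$ along some sequence $\lambda\to\infty$. In this subsection $\lambda$ runs through a fixed sequence. Sets, functions and translations may depend on $\lambda$, while linear maps and numbers of factors do not. All sets and functions are Borel, and ``bounded'' means bounded independently of $\lambda$. We write $X\lessapprox1$ for $X\le\lambda^{o(1)}$ and $X\gtrapprox1$ for $X\ge\lambda^{-o(1)}$, uniformly in any free variables. A set is \emph{large} if it is bounded and has measure $\gtrapprox1$.

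Let $\zeta(\br;w)$ be a partially defined function of vector variables $\br=(r_1,\dots,r_k)$ and a Euclidean parameter $w$. We say that $\zeta$ has \emph{lower order} on a set $D$ if
\[ |\zeta-\zeta_1-\dots-\zeta_k|\lessapprox1\quad\text{on }D, \]
where $\zeta_i(\br;w)$ does not depend on $r_i$. We call $\zeta$ \emph{negligible} if every large subset of its domain has a large subset on which $\zeta$ has lower order. We will use three properties.
\begin{itemize}
\item[(N1)] Restrictions and fixed linear combinations of negligible functions are negligible.
\item[(N2)] Negligibility is preserved by composition with an affine surjection $(\br;w)\mapsto(\br';w')$ with bounded constant term, provided that $r_i'$ depends only on $(r_i,w)$ and $w'$ only on $w$.
\item[(N3)] If $\zeta$ has lower order on a large set, then any of the parameters can be fixed so that $\zeta$ has lower order on a large slice.
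\end{itemize}
For (N1), pass to subsets repeatedly. Property (N3) is Fubini's theorem. For (N2), let $D$ be a large set. There is a large set of points over which the fibre of $D$ has measure $\gtrapprox1$. Apply the definition to this set and take the preimage in $D$.

\subsubsection{Frequencies of derivatives}
The next lemma takes the place of Lemma \ref{inverse}. For a tuple $\psi=(\psi^1,\dots,\psi^k)$ of linear maps we write $\psi\br=(\psi^1r_1,\dots,\psi^kr_k)$.

\begin{lemma}\label{freq}
Let $k\ge1$, and let $f$ be $1$-bounded with bounded support in $A=\RR^\kappa$. If $\norm f_{U^{k+2}}\gtrapprox1$, then there are a large set $S\subset A^k$ and a map $\xi:S\to A$ with the following properties.
\begin{enumerate}
\item[(a)] $|\widehat{\Delta_\bh f}(\xi(\bh))|\gtrapprox1$ for $\bh\in S$.
\item[(b)] Let $U$ be a Euclidean space. Suppose that finitely many fixed $c_a\in A$ and $\psi_a^i\in\operatorname{Hom}_\RR(U,A)$ satisfy $\sum_ac_a\otimes\psi_a^1\otimes\dots\otimes\psi_a^k=0$. Then $\sum_ac_a\cdot\xi(\psi_a\br+\bt_a)$ is a negligible function of $\br\in U^k$, with parameters $\bt_a\in A^k$.
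\end{enumerate}
\end{lemma}
\begin{proof}
We have $\norm f_{U^{k+2}}^{2^{k+2}}=\int\norm{\widehat{\Delta_\bh f}}_4^4\,d\bh$. By Plancherel's theorem, (a) holds on a large set $S_0$ for some $\xi$. To make $\xi$ measurable, take the first suitable point in an enumeration of $\QQ^\kappa$.

\emph{Step 1: additive quadruples.} An \emph{$i$-quadruple} consists of points $\bh^1,\dots,\bh^4\in A^k$ that agree outside the $i$-th coordinate and satisfy $\bh^1-\bh^2-\bh^3+\bh^4=0$. The $i$-quadruples form a vector space. We claim that for every large $S'\subset S_0$ and every $i$, there is a large set of $i$-quadruples in $S'$ with
\begin{equation}\label{quad}
|\xi(\bh^1)-\xi(\bh^2)-\xi(\bh^3)+\xi(\bh^4)|\lessapprox1.
\end{equation}
For a large set of values of the other coordinates, the slice of $S'$ has measure $\gtrapprox1$. Fix such values, and let $F$ be $f$ differenced in those coordinates. By (a), there is a $1$-bounded function $\beta$, supported on the slice, such that
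\[ \Big|\iint F(v)\overline{F(u)}\,\beta(v-u)e(-\xi(v-u)\cdot u)\,du\,dv\Big|\gtrapprox1. \]
Apply \eqref{box} to remove $F(v)\overline{F(u)}$. The four differences $v-u$, $v'-u$, $v-u'$, $v'-u'$ that appear give an $i$-quadruple. When they are fixed, $u$ ranges over a box. The integral in $u$ is then $O((1+X)^{-1})$, where $X$ is the left side of \eqref{quad}. This proves the claim.

\emph{Step 2: translations.} We find a large $S\subset S_0$ such that, with $\xi$ restricted to $S$,
\begin{equation}\label{transl}
\xi(\bh+\bt)-\xi(\bh)\quad\text{is a negligible function of }(\bh;\bt).
\end{equation}
Fix the $i$-th coordinate of $\bh^4$ in Step 1. This gives a large set of moves inside $S'$ of the form $h_i\mapsto h_i+t_i$. Under such a move, $\xi$ changes by a function of $(\bh,t_i)$ that does not depend on $h_i$, up to an error $\lessapprox1$. We can therefore choose large sets $S_0\supset S_1\supset\dots\supset S_k$ such that, from each point of $S_i$, the moves of this kind in direction $i$ into $S_{i-1}$ have measure $\gtrapprox1$. Composing moves in the directions $k,\dots,1$ gives a large set $\mathcal E\subset S_0\times S_0$ such that
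\begin{equation}\label{edge}
|\xi(\bh+\bt)-\xi(\bh)-Y(\bh;\bt)|\lessapprox1\quad\text{when }(\bh,\bh+\bt)\in\mathcal E,
\end{equation}
where $Y$ is a sum of functions that each omit some $h_i$.

View $\mathcal E$ as a bipartite graph of density $\delta\gtrapprox1$ between two copies of a cube with normalized measure. Call a pair of left vertices \emph{bad} if their common neighbours have measure less than $\delta^2/32$. For a right vertex $y$, let $N_y$ be its neighbourhood, and let $\beta_y$ be the measure of the set of bad pairs in $N_y^2$. The mean of $|N_y|^2$ is at least $\delta^2$, and that of $\beta_y$ is at most $\delta^2/32$. So $|N_y|^2-16\beta_y\ge\delta^2/2$ for some $y$. Let $S$ consist of the points of $N_y$ that form a bad pair with at most a quarter of $N_y$. Then $|S|\ge\frac34|N_y|$. For any two points of $S$, at least half of $N_y$ forms a bad pair with neither. Hence \emph{any} two points of $S$ are joined by a set of paths of length four that has measure $\gtrsim\delta^5$.

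Now take a large set of $(\bh;\bt)$ with $\bh,\bh+\bt\in S$. Write the inner vertices of a path from $\bh$ to $\bh+\bt$ as $\bh+\bs_1,\bh+\bs_2,\bh+\bs_3$. By Fubini's theorem, one choice of $\bs_1,\bs_2,\bs_3$ gives a path for a large subset of these $(\bh;\bt)$. On that subset, \eqref{edge} shows that $\xi(\bh+\bt)-\xi(\bh)$ differs by $\lessapprox1$ from
\[ Y(\bh;\bs_1)-Y(\bh+\bs_2;\bs_1-\bs_2)+Y(\bh+\bs_2;\bs_3-\bs_2)-Y(\bh+\bt;\bs_3-\bt). \]
This proves \eqref{transl}.

\emph{Step 3: proof of (b).} By the definition of the tensor product, the formal sum $\sum_ac_a[\psi_a]$ with coefficients in $A$ is a finite sum of relations
\begin{equation}\label{relation}
c\,([\psi_{(1)}]-[\psi_{(2)}]-[\psi_{(3)}]),\qquad c\in A,
\end{equation}
where the three tuples agree outside one place $i$, and $\psi_{(1)}^i=\psi_{(2)}^i+\psi_{(3)}^i$. Let $\psi_{(4)}$ be the tuple that agrees with them elsewhere and has $0$ in place $i$.

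Let $D$ be a large subset of the domain of the function in (b). We introduce further parameters of two kinds.
\begin{itemize}
\item For each relation \eqref{relation}, we take an $i$-quadruple $(\bs^1,\dots,\bs^4)$. We require the points $\psi_{(l)}\br+\bs^l$ to form one of the quadruples that Step 1 provides for $S'=S$.
\item For each distinct tuple $\psi$ that has appeared, we take $\bs_\psi\in A^k$ and require $\psi\br+\bs_\psi\in S$.
\end{itemize}
For fixed $\br$, each requirement describes a translate of a large set. We thus obtain a large set $D'$ lying over $D$. On $D'$, put $X_\psi=\xi(\psi\br+\bs_\psi)$.

By \eqref{transl} and (N2), the functions $\xi(\psi_a\br+\bt_a)-X_{\psi_a}$ and $\xi(\psi_{(l)}\br+\bs^l)-X_{\psi_{(l)}}$ are negligible on $D'$. Also, $X_{\psi_{(4)}}$ does not depend on $r_i$. So \eqref{quad} shows that $X_{\psi_{(1)}}-X_{\psi_{(2)}}-X_{\psi_{(3)}}$ is negligible. Summing over the relations, we find that $\sum_ac_a\cdot X_{\psi_a}$ is negligible on $D'$, and hence so is $\sum_ac_a\cdot\xi(\psi_a\br+\bt_a)$. The latter therefore has lower order on a large subset of $D'$. Fixing the new parameters by (N3) gives the required subset of $D$.
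\end{proof}

A phase of degree $k+1$ is multiplied by $2^{k+1}$ when its variable is doubled, up to terms of lower degree. Lemma \ref{freq} allows us to use this fact to lower the order of a Gowers norm.

\begin{lemma}\label{lower}
Let $k$ and $f$ be as in Lemma \ref{freq}, with $\norm f_{U^{k+2}}\gtrapprox1$, and let $M=2^{k+1}$. For some bounded $\ba=(a_0,\dots,a_M)$, the function
\[ f_\ba(u)=f(2u+a_0)\prod_{l=1}^M\overline{f(u+a_l)} \]
satisfies $\norm{f_\ba}_{U^{k+1}}\gtrapprox1$.
\end{lemma}
\begin{proof}
We have $2c\otimes(2I)^{\otimes k}=Mc\otimes I^{\otimes k}$ for every $c\in A$. So Lemma \ref{freq}(b), applied to each component, shows that
\[ \zeta(\br)=2\xi(2\br+\bt)-M\xi(\br+\bt') \]
is negligible. The part of its domain where $\br$ lies in the unit cube has measure $|S|^2$. We may therefore fix bounded $\bt,\bt'$ so that $\zeta$ has lower order on a large subset $D$ of the unit cube. With $a_M=0$, put
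\[ F_{\br,\ba}(u)=(\Delta_{2\br+\bt}f)(2u+a_0)\prod_{l=1}^M\overline{(\Delta_{\br+\bt'}f)(u+a_l)}. \]
This vanishes unless $u$ and $\ba$ are bounded. For $\br\in D$, write $\xi_0=\xi(2\br+\bt)$ and $\xi_1=\xi(\br+\bt')$. Then
\[ \int\widehat{F_{\br,\ba}}(\zeta(\br))\,e\Big(-\xi_0\cdot a_0+\xi_1\cdot\sum_{l=1}^{M-1}a_l\Big)da_0\cdots da_{M-1}
=\widehat{\Delta_{2\br+\bt}f}(\xi_0)\,\Big(\overline{\widehat{\Delta_{\br+\bt'}f}(\xi_1)}\Big)^M, \]
which has modulus $\gtrapprox1$. Thus $\int|\widehat{F_{\br,\ba}}(\zeta(\br))|\,d\ba\gtrapprox1$ on $D$.

The functions $\widehat{F_{\br,\ba}}$ have bounded Lipschitz constants. By the pigeonhole principle, we may shrink $D$ so that the error $\zeta-\sum\zeta_i$ is constant to within any prescribed precision $\gtrapprox1$. So we may replace $\zeta$ by an exact sum $\zeta'$ of functions that each omit some $r_i$. For some $\ba$ we then have
\[ \int_{[0,1]^{\kappa k}}|\widehat{F_{\br,\ba}}(\zeta'(\br))|^2d\br
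=\int_{[0,1]^{\kappa k}}\iint F_{\br,\ba}(u+r_0)\overline{F_{\br,\ba}(u)}\,e(-\zeta'(\br)\cdot r_0)\,du\,dr_0\,d\br\gtrapprox1. \]
Let $a_0'=a_0+\sum t_i$, and $a_l'=a_l+\sum t_i'$ for $l\ge1$. For fixed $u$, the integrand is $f_{\ba'}(u+r_0+\dots+r_k)$ times a split function of $r_0,\dots,r_k$ with bounded support. Lemma \ref{vdc} gives $\norm{f_{\ba'}}_{U^{k+1}}\gtrapprox1$.
\end{proof}

\subsubsection{Removing the functions one at a time}

\begin{lemma}\label{top}
Let $(\pi_j)$ be transverse, let $P$ have degree $k+1\ge1$, and let $T(v^0,\dots,v^k)=\partial_{v^0}\cdots\partial_{v^k}P$. Let $\eta_\lambda$ be smooth with bounded support and with each derivative bounded. Suppose that
\begin{equation}\label{hyp}
\Big|\int e(\lambda P(x))\prod_jf_j(\pi_jx)\,\eta_\lambda(x)\,dx\Big|\gtrapprox1
\end{equation}
for some $1$-bounded $f_j$. Then
\begin{equation}\label{additive}
T(v^0,\dots,v^k)=\sum_j\beta_j(\pi_jv^0,\dots,\pi_jv^k)
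\end{equation}
for some maps $\beta_j:A_j^{k+1}\to\RR$, not necessarily measurable, that are additive in each variable.
\end{lemma}
\begin{proof}
If $k=0$, integration by parts shows that $T$ vanishes on $\bigcap\ker\pi_j$, and \eqref{additive} follows. Let $k\ge1$. Regard $T$ as a $\QQ$-linear map on $V^{\otimes(k+1)}$. If it vanishes on $\bigcap_j\ker\pi_j^{\otimes(k+1)}$, then it factors through $\bigoplus_jA_j^{\otimes(k+1)}$, which gives \eqref{additive}. So suppose, for a contradiction, that finitely many vectors $v_a^i\in V$ satisfy
\begin{equation}\label{witness}
\sum_a\pi_jv_a^0\otimes\dots\otimes\pi_jv_a^k=0\quad\text{for all }j,\qquad \tau:=\sum_aT(v_a^0,\dots,v_a^k)\ne0.
\end{equation}

\emph{Step 1: an invariant.} For a map $\theta:E\to V$, where $E\subset V^k$, put
\[ W\theta(\br;\bt)=\sum_av_a^0\cdot\theta(r_1v_a^1+t_{a,1},\dots,r_kv_a^k+t_{a,k}),\qquad\br\in\RR^k,\quad t_{a,i}\in V. \]
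For a fixed real number $c$, we say that $\theta$ has \emph{type $c$} if $W\theta-c\lambda r_1\cdots r_k$ is negligible. By (N1) and (N2), types add, and they are unchanged by restrictions and bounded translations. If $\theta$ has type $c$, then $\by\mapsto2\theta(2\by)$ has type $2^{k+1}c$.

For $0\le j\le n$, let $\mathcal H_j$ be the class of functions on $V\times V^k$ of the form
\[ H(x,\by)=1_E(\by)\,e(x\cdot\theta(\by))\,b(x,\by)\prod_{i\le j}f_i\big(\pi_i(x+y_1+\dots+y_k)\big). \]
Here $\theta:E\to V$ has a nonzero type, $b$ is a split function of $x,y_1,\dots,y_k$ with bounded support, and the $f_i$ are arbitrary $1$-bounded functions. We show by downward induction on $j$ that
\begin{equation}\label{stage}
\Big|\int H\Big|\gtrapprox1\quad\text{for some }H\in\mathcal H_j.
\end{equation}
For $j=n$, replace $x$ by $x+y_1+\dots+y_k$ in \eqref{hyp} and average over $\by$ in the unit cube. Restrict $x$ to a large cube, and replace $\eta_\lambda$ by a character using Fourier inversion. Each monomial of $P(x+\sum y_i)-T(x,\by)$ omits one of the $k+1$ variables. So \eqref{stage} holds with $\theta$ defined by $x\cdot\theta(\by)=\lambda T(x,\by)$. This $\theta$ has type $\tau$.

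\emph{Step 2: control by a Gowers norm.} Suppose that \eqref{stage} holds for some $j\ge1$. Put $\Pi(x,\by)=\pi_j(x+\sum y_i)$, and write $H=H'\cdot(f_j\circ\Pi)$ with $H'\in\mathcal H_{j-1}$. Let $f=\Pi_*H'$ be the pushforward. Here and below, we multiply $H'$ by a small constant to make $f$ $1$-bounded. By the Cauchy--Schwarz inequality,
\[ \int H'\cdot(\overline f\circ\Pi)=\int|f|^2\gtrapprox1. \]
We now repeat the proof of Lemma \ref{uniform} with $K=k+n+1$ right inverses $\sigma_l$ of $\pi_j$. We shift $y_l$ by $\sigma_lz_l$ for $l\le k$, and we shift $x$ by $\sum_{l>k}\sigma_lz_l$. For each $i<j$, we choose one $\sigma_l$ with $l>k$ to have range in $\ker\pi_i$. The phase $x\cdot\theta(\by)$ is linear in $x$, and $x$ is shifted by at least two variables. Hence $H'$ becomes a split function of $z$, and Lemma \ref{vdc} gives $\norm f_{U^K}\gtrapprox1$.

\emph{Step 3: lowering the order.} Suppose that $\norm f_{U^{l+2}}\gtrapprox1$ with $l>k$. Apply Lemma \ref{lower} with $l$ in place of $k$, obtaining $M=2^{l+1}$ and $\ba$. Fix a bounded $w_M\in\Pi^{-1}(a_M)$. For $w_i\in\Pi^{-1}(a_i)$, $0\le i<M$, put
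\[ H_\bw(z)=H'(2z+w_0)\prod_{i=1}^M\overline{H'(z+w_i)},\qquad z=(x,\by). \]
This vanishes unless $\bw$ is bounded. Integrating over the fibres gives $\int\Pi_*H_\bw\,d\bw=f_\ba$. By Minkowski's inequality, $\norm{\Pi_*H_\bw}_{U^{l+1}}\gtrapprox1$ for some $\bw$. The function $H_\bw$ has the same form as $H'$, with the type multiplied by $2^{k+1}-2^{l+1}\ne0$. So $H_\bw\in\mathcal H_{j-1}$, and we may use it in place of $H'$. After finitely many such replacements, we have $\norm f_{U^{k+2}}\gtrapprox1$.

\emph{Step 4: removing $f_j$.} Take $S$ and $\xi$ from Lemma \ref{freq}. Integrating (a) over $S$ and separating the factor $f(u+\sum h_i)$ of $\Delta_\bh f(u)$, we obtain
\[ \Big|\iint f(u+h_1+\dots+h_k)\Phi(u,\bh)\,du\,d\bh\Big|\gtrapprox1,\qquad\Phi(u,\bh)=1_S(\bh)e(-u\cdot\xi(\bh))b'(u,\bh), \]
where $b'$ is split with bounded support. For $\bc=(c_0,\dots,c_k)\in A_j^{k+1}$ with $\sum c_i=0$, put
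\[ H_\bc(x,\by)=H'(x,\by)\,\Phi(\pi_jx+c_0,\pi_jy_1+c_1,\dots,\pi_jy_k+c_k). \]
Since $f=\Pi_*H'$, the integral above is a constant multiple of $\iint H_\bc\,dz\,d\bc$. Only bounded $\bc$ contribute, so $|\int H_\bc|\gtrapprox1$ for some $\bc$. In passing from $H'$ to $H_\bc$, the map $\theta$ changes by
\[ \by\mapsto-\pi_j^{\mathsf T}\xi(\pi_jy_1+c_1,\dots,\pi_jy_k+c_k). \]
This map has type $0$. Indeed, by \eqref{witness}, Lemma \ref{freq}(b) applies with $U=\RR$, coefficients $\pi_jv_a^0$ and maps $\psi_a^i(r)=r\pi_jv_a^i$; we then use (N2) and the surjectivity of $\pi_j$. Thus $H_\bc\in\mathcal H_{j-1}$, and the induction is complete.

\emph{Step 5: the contradiction.} Apply \eqref{box} to \eqref{stage} with $j=0$. For a cube $Z_0$, this gives
\[ \iint\prod_{\omega\in\{0,1\}^k}1_E(\by^\omega)\,\Big|\int_{Z_0}e\Big(x\cdot\sum_\omega(-1)^{|\omega|}\theta(\by^\omega)\Big)dx\Big|^2d\by^0d\by^1\gtrapprox1, \]
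where $\by^0,\by^1$ range over a bounded set. So $|\sum_\omega(-1)^{|\omega|}\theta(\by^\omega)|\lessapprox1$ on a large set of $(\by^0,\by^1)$. Fixing $\by^1$, we see that $\theta$ has lower order on a large set $E'\subset E$.

The set of $(\br;\bt)$ with $\br\in[0,1]^k$ for which all arguments of $\theta$ in $W\theta$ lie in $E'$ is large, and $W\theta$ has lower order on it. Since $\theta$ has type $c\ne0$, it follows from (N3) that $c\lambda r_1\cdots r_k$ has lower order on a large set $D\subset[0,1]^k$. By \eqref{box} with $F=1_D$, the pairs $(\br^0,\br^1)$ with all $\br^\omega\in D$ form a large set. For such a pair, the alternating sum over $\omega$ gives
\[ \lambda\prod_{i=1}^k|r_i^1-r_i^0|\lessapprox1. \]
But this holds only on a set of measure at most $\lambda^{-1/k+o(1)}$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of (3) of Theorem \ref{Main}]
The formally degenerate polynomials form a translation invariant vector space that contains the constants. So we can write $P=P'+Q$, where $Q$ is formally degenerate and the leading homogeneous part of $P'$ is not. Suppose that power decay fails. Then \eqref{hyp} holds for the phase $P'+Q$ along some sequence.

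We remove $Q$ by differencing. Suppose that \eqref{hyp} holds for $P'+Q_\lambda$, where $Q_\lambda$ is formally degenerate with bounded coefficients. By (2), $|\Lambda(-\lambda Q_\lambda;f_1',\dots,f_n')|\gtrapprox1$ for some $1$-bounded $f_j'$. Multiply the two integrals, write the second variable as $x+h$, and fix a suitable bounded $h$. We obtain \eqref{hyp} for the phase $P'(x)+Q_\lambda(x)-Q_\lambda(x+h)$ and the cutoff $\eta_\lambda(x)\eta(x+h)$. The new formally degenerate part has lower degree.

After finitely many steps, \eqref{hyp} holds for $P'$ itself, and Lemma \ref{top} applies. Setting $v^0=\dots=v^k=x$ in \eqref{additive} shows that the leading part of $P'$ is formally degenerate. This contradicts the choice of $P'$.
\end{proof}

\section{Corollaries}
It remains to compare the two notions of degeneracy. For transverse families with algebraic coefficients they agree.

\begin{cor}\label{algebraic}
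If $(\pi_j)$ is transverse and all its matrix entries are algebraic, then every nondegenerate polynomial has power decay.
\end{cor}
\begin{proof}
By Theorem \ref{Main}(3), it suffices to show that a formally degenerate $P$ is degenerate. By induction on the degree, we need only show that its leading part is degenerate. Theorem \ref{Main}(2) and Lemma \ref{top} give \eqref{additive}.

Let $\mathbb K\subset\RR$ be a number field containing the entries, and restrict \eqref{additive} to $\mathbb K^m$. We have $\mathbb K\otimes\CC\cong\prod_\sigma\CC$, where $\sigma$ runs over the complex embeddings of $\mathbb K$. So a complex-valued multiadditive function of vectors $u^0,\dots,u^k$ over $\mathbb K$ is uniquely a sum, over tuples of embeddings, of complex multilinear forms in $\sigma_0u^0,\dots,\sigma_ku^k$. Composition with the $\mathbb K$-linear maps $\pi_j$ respects this decomposition. Take the component in which every $\sigma_i$ is the inclusion, and then take real parts. This gives \eqref{additive} with real multilinear $\beta_j$, first on $\mathbb K^m$ and then on $V$ by continuity.
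\end{proof}

The next two corollaries answer the question of Christ, Li, Tao and Thiele. Their negative assertions use only part (2) of Theorem \ref{Main}.

\begin{cor}\label{four}
Let $t\in\RR\setminus\{0,1\}$, and consider the maps $u$, $v$, $u+v$, $u+tv$ from $\RR^2\times\RR^2$ to $\RR^2$. The polynomial $P=u_1v_2$ is nondegenerate, and $\Lambda(\lambda P)\to0$. It has power decay if $t$ is algebraic, whereas $\Lambda(\lambda P)=\lambda^{-o(1)}$ if $t$ is transcendental.
\end{cor}
\begin{proof}
The family is transverse. The operator $\partial_{u_1}\partial_{v_2}-\partial_{u_2}\partial_{v_1}$ annihilates every polynomial in $au+bv$, for $a,b\in\RR$, and sends $P$ to $1$. So $P$ is nondegenerate, and the positive assertions follow from Theorem \ref{Main}(1) and Corollary \ref{algebraic}.

If $t$ is transcendental, then $d/dt$ extends from $\QQ(t)$ to a derivation $\mathsf D$ of the field $\RR$. Put $q(z)=z_1\mathsf Dz_2$ for $z\in\RR^2$. Since $\mathsf D(u_2+tv_2)=\mathsf Du_2+t\mathsf Dv_2+v_2$, we have
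\[ u_1v_2=q(u+tv)-t\,q(u+v)+(t-1)q(u)+\big((t-t^2)q(v)-tv_1v_2\big). \]
Thus $P$ is formally degenerate, and Theorem \ref{Main}(2) applies.
\end{proof}

The second example is an instance of the light cone configuration considered in \cite{CLTT}.

\begin{cor}\label{cone}
Let $t\in\RR$ be transcendental, and let $\pi_j(x)=x_0+t^jx_1+t^{2j}x_2$ on $\RR^3$, for $0\le j\le8$. Then $P=x_1^2$ is nondegenerate and $\Lambda(\lambda P)\to0$, but $\Lambda(\lambda P)=\lambda^{-o(1)}$.
\end{cor}
\begin{proof}
The operator $\partial_{x_0}\partial_{x_2}-\partial_{x_1}^2$ annihilates every polynomial in $\pi_j$, but not $P$. So $P$ is nondegenerate, and Theorem \ref{Main}(1) applies.

Let $X$ and $Y$ act on $\mathcal M=\RR\otimes\RR$ as multiplication by $t$ in the first and second factor respectively. Then $\mathcal M$ is a direct sum of copies of $\QQ(X)\otimes\QQ(Y)\subset\QQ(X,Y)$, so it is a torsion-free $\QQ[X,Y]$-module. We have
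\[ \pi_jx\otimes\pi_jx=\sum_{0\le a,b\le2}(X^aY^b)^j\,(x_a\otimes x_b),\qquad 0\le j\le 8. \]
The matrix of this system has a nonzero Vandermonde determinant. It therefore defines an injective map $\mathcal M^9\to\mathcal M^9$, which has a $\QQ$-linear left inverse. Hence $x_1\otimes x_1=\sum_jL_j(\pi_jx\otimes\pi_jx)$ for some maps $L_j:\mathcal M\to\mathcal M$. Applying the multiplication map $\mathcal M\to\RR$ shows that $P$ is formally degenerate, and Theorem \ref{Main}(2) applies.
\end{proof}

Finally, the same dichotomy holds for the sublevel sets studied in \cite{CLTT,ChristSub}. Let $\Sigma(\eps)$ be the supremum, over real Borel functions $g_j$, of the integral of $\eta$ over the set $\{|P-\sum_jg_j\circ\pi_j|\le\eps\}$.

\begin{cor}
Let $(\pi_j)$ be transverse and let $P$ be nondegenerate. Then $\Sigma(\eps)\to0$ as $\eps\to0$. Moreover, $\Sigma(\eps)=O(\eps^c)$ for some $c>0$ if and only if $P$ is not formally degenerate.
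\end{cor}
\begin{proof}
Choose a Schwartz function $w$ with $\widehat w\ge1_{[-1,1]}$. Then $\Sigma(\eps)\le\int|w(s)|\Lambda(|s|P/\eps)\,ds$, so the upper bounds follow from (1) and (3) of Theorem \ref{Main}. If $P$ is formally degenerate, then \eqref{sublevel} gives $\Sigma(\eps)\ge\eps^{o(1)}$.
\end{proof}

\end{document}
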